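# Curves on surface singularities and a categorification of $q$-series invariants of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homology theory is constructed for negative definite plumbed 3-manifolds other than lens spaces. Its graded Euler characteristic is the one-sided form of the $\widehat Z$-invariant, including the second variable of Akhmechet, Johnson and Krushkal. Radial limits of this Euler characteristic give the ${\rm SU}(2)$ quantum invariants. The theory is the first page of a spectral sequence converging to lattice homology, and hence, over $\mathbb F_2$, to Heegaard Floer homology. The groups are the homology of the spaces of curves with given Milnor number on a surface singularity whose link is the manifold.

## 1. Introduction

Khovanov homology connects quantum topology with gauge theory in two steps. Its Euler characteristic is the Jones polynomial, and it starts spectral sequences that converge to Floer homology [OS, KM]. It is a long-standing problem to find a theory playing this role for closed 3-manifolds. Gukov, Pei, Putrov and Vafa [GPV, GPPV] predicted that its Euler characteristic should be a $q$-series $\widehat Z$ whose limits at roots of unity give the Witten–Reshetikhin–Turaev (WRT) invariants. They defined the series for negative definite plumbed manifolds, and Murakami [Mu] proved the statement about limits. For the same manifolds, Heegaard Floer homology is computed by Némethi's lattice homology [N1, Z].

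Akhmechet, Johnson and Krushkal [AJK] combined these two theories into one invariant. They label the graded root, which encodes the degree zero part of lattice homology, by polynomials converging to a two-variable refinement of $\widehat Z$. They leave open the problem of categorifying the series. We construct a categorification and show that it is related to Floer homology by a spectral sequence.

Let $Y$ be a negative definite plumbed 3-manifold. Throughout, we assume that $Y$ is neither $S^3$ nor a lens space. It is the link of a normal surface singularity $(X,0)$. A reduced curve germ $C\subset(X,0)$ has a class in $H_1(Y)$, a number of branches $b$, and a rational Milnor number $\mu$. For $h\in H_1(Y)$, the curves of class $h$ with given $\mu$ and $b$ form an algebraic variety $\Sigma^{\mu,b}$, up to affine bundles. We let $\mathcal H^{\mu,b}_{i,n}(Y,h)$ be its weight homology, with coefficients in $R=\mathbb Z$ or a field. For $R=\mathbb Q$ this is ordinary Borel–Moore homology, graded by degree and weight.

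Let $\widehat Z^+_h(q,t)$ be the series that [AJK] attach to their admissible family $\widehat F^+$. At $t=1$ it is the integral of [GPPV] taken over the contour $|z_v|=1+\varepsilon$. Write $s$ for the number of vertices of the plumbing and $\kappa$ for its canonical class.

**Theorem 1.1.** *The groups $\mathcal H^{\mu,b}_{i,n}(Y,h)$ are invariants of the 3-manifold $Y$ and the class $h$. Their total rank is finite for each $\mu$, and*
$$\widehat Z^+_h(q,t)=q^{-\frac{\kappa^2+s+2}{4}}\sum_{\mu,b,i,n}(-1)^{i+2n+b}\,q^{\mu}\,t^{b-1}\operatorname{rk}\mathcal H^{\mu,b}_{i,n}(Y,h).$$

So the variable $q$ records the Milnor number of a curve, and the variable $t$ of [AJK] counts its branches. Letting curves degenerate produces differentials.

**Theorem 1.2.** *There is a spectral sequence of $R[U]$-modules with $E^1=\mathcal H(Y,h)$ which converges to the lattice homology of $Y$ in a spin$^c$ structure $\mathfrak s_h$. The differential $d^r$ lowers $i$ by one, preserves $n$, and raises $\mu$ by $r$. The groups on every page are invariants of $(Y,h)$. For $R=\mathbb F_2$ the spectral sequence converges to $HF^-(Y,\mathfrak s_h)$.*

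For a Seifert manifold, the series of [GPPV] is the average of $\widehat Z^+$ over two conjugate spin$^c$ structures. For a Seifert homology sphere it equals $\widehat Z^+$. For other graphs, [GPPV] average over several contours, and we do not categorify that average. The single contour has the same quantum content, as the next result shows. Put $\mathbf e(a)=e^{2\pi ia}$; the remaining notation is fixed in Section 2.

**Theorem 1.3.** *For every $r\ge2$,*
$$\mathrm{WRT}_r(Y)=\lim_{\tau\to0^+}\frac{1}{4i\sin(\pi/r)\sqrt{|\det M|}}\sum_{[g],[c]\in H_1(Y)}\mathbf e\big(-rg^2-g^tM^{-1}(2c+\omega)\big)\,\widehat Z^+_{[c]}\big(e^{2\pi i/r-\tau},1\big).$$

Thus a single homology theory yields the WRT invariants through its Euler characteristic and Heegaard Floer homology through its differentials. We do not claim that it coincides with the BPS homology of [GPV].

Several earlier ideas enter the construction.

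- Campillo, Delgado and Gusein-Zade [CDG] compute Poincaré series of singularities as Euler characteristics of spaces of divisors. Gukov, Katzarkov and Svoboda [GKS] compare the integrand of $\widehat Z$ with the topological Poincaré series.
- Gorsky and Némethi [GN] describe the link Floer homology of a plane curve through spaces of functions with prescribed valuations. Némethi [N2] studies related filtrations on the lattice homology of surfaces.
- The spaces of Cartier divisors that we use were studied by Nagy and Némethi [NN]. Filtering a function space by singularity type is Vassiliev's method [V].
- Park [P] interprets the analogue of $\widehat Z$ for homogeneous braid knots as a count of flow loops. Sugimoto [S] proposes a representation-theoretic categorification for Seifert manifolds, of a different kind from ours.

Sections 2 and 3 give background, and Section 4 proves that $\mu$ is semicontinuous. The invariant is constructed in Section 5. Section 6 completes the proof of Theorem 1.1 and proves Theorem 1.3. Section 7 proves Theorem 1.2 and computes an example.

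## 2. Negative definite plumbed 3-manifolds

This section fixes notation, following [AJK] where possible.

### 2.1. Plumbings and singularities

Let $\Gamma$ be a negative definite plumbing tree for $Y$, with $s$ vertices, weights $m_v$, degrees $\delta_v\ge1$, and matrix $M$. We write
$$\langle x,y\rangle=x^tMy,\qquad \ell^2=\ell^tM^{-1}\ell,\qquad |\nu|=\sum\nu_v,\qquad \mathbf 1=(1,\dots,1).$$
All entries of $-M^{-1}$ are positive. Put
$$\kappa_v=-m_v-2,\qquad \omega_v=\delta_v-2,\qquad\text{so that }\ \omega=\kappa+M\mathbf 1.$$

By Grauert's criterion, $\Gamma$ is the dual graph of a good resolution $\widetilde X\to X$ of a normal surface singularity with link $Y$. Let $E=\bigcup E_v$ be the exceptional divisor; we call its double points *nodes*. We identify $x\in\mathbb Z^s$ with the cycle $\sum x_vE_v$, and write $E_I=\sum_{v\in I}E_v$.

Two negative definite trees for $Y$ are related by Neumann moves [Ne], which correspond to blowing up points of $E$. We identify $H_1(Y)=\mathbb Z^s/M\mathbb Z^s$. As in [AJK], an *invariant of $(Y,h)$* is an object unchanged by these moves, with $h$ carried along.

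### 2.2. Lattice homology

Fix $c\in\mathbb Z^s$ representing $h$. Put $k=\kappa-2c$ and $\mathfrak s_h=[k]\in\mathrm{spin}^c(Y)$. Let
$$\chi_k(x)=-\tfrac12\big(k\cdot x+\langle x,x\rangle\big).$$
Let $S_n\subset\mathbb R^s$ be the union of the lattice cubes on whose vertices $\chi_k\le n$. It is contractible for large $n$ [N1].

*Lattice homology* is $\bigoplus_{i,n}H_i(S_n;R)$, with $U$ induced by the inclusions $S_n\subset S_{n+1}$. Zemke [Z, Theorem 1.1] proved that over $\mathbb F_2$ it is isomorphic to $HF^-(Y,\mathfrak s_h)$ as a relatively graded $\mathbb F_2[U]$-module.

Changing $c$ shifts $n$ by a constant. The combination $i-2n+(k^2+s)/4$, the Maslov grading, is independent of $c$. The index $n$ is understood in this sense throughout.

### 2.3. The two-variable series

For $|z|>1$ we have
$$(z-z^{-1})^{2-d}=\sum_{a\ge0}(-1)^a\binom{2-d}{a}z^{-(2a+d-2)}.$$
These coefficients form the family $\widehat F^+$ of [AJK]. The associated series, denoted there $P^\infty_{\widehat F^+,[\kappa+2c]}$, is
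$$\widehat Z^+_h(q,t)=q^{-\frac{3s+\sum m_v}{4}}\sum_{\nu\ge0,\ [\nu]=h}(-1)^{|\nu|}\prod_v\binom{2-\delta_v}{\nu_v}\;q^{-\frac{(2\nu+\omega)^2}{4}}\,t^{|\nu|-1}.\tag{2.1}$$
Note that its spin$^c$ label is $[\kappa+2c]$, whereas $\mathfrak s_h=[\kappa-2c]$.

## 3. Weight homology

This section lists the facts we need about the homology of complex varieties. Let $\mathbf{DM}(S)$ be the stable $\infty$-category of integral motives over a variety $S$, with its six operations [CD]. For $p\colon Z\to\operatorname{Spec}\mathbb C$, put $M^c(Z)=p_*p^!\mathbb Z$.

**(W1)** [B1, B2] Suppose a triangulated category is generated, as a thick subcategory, by an additive subcategory $\mathcal P$ with $\operatorname{Hom}(P,P'[i])=0$ for all $i>0$. Then each additive functor from $\mathcal P$ to $R$-modules extends to a homological functor vanishing on $\mathcal P[i]$ for $i\neq0$. The extension is unique up to isomorphism.

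Apply this to Chow motives and the functor $H_j(-;R)$. The result is the *weight homology* $H^{\rm w}_{i,j}$ of Gillet and Soulé [GS, KS], in which $i$ is the homological degree. We write $H^{\rm w}_{i,j}(Z)$ for its value on $M^c(Z)$. Over $\mathbb Q$ it is $\operatorname{Gr}^W_{-j}H^{BM}_{i+j}(Z)$.

**(W2)** The module $\bigoplus_{i,j} H^{\rm w}_{i,j}(Z)$ is finitely generated, and it has the following properties.

- It vanishes for $j>2\dim Z$, and $\sum(-1)^{i+j}\operatorname{rk}H^{\rm w}_{i,j}(Z)=\chi(Z)$.
- A closed subvariety and its complement give a long exact sequence for each $j$.
- Passing to an affine bundle of rank $r$, that is, a torsor under a vector bundle, raises $j$ by $2r$.
- The first Chern class of a line bundle acts, lowering $j$ by $2$.

**(W3)** [DJK] Refined Gysin maps commute with proper pushforward. For the zero locus of a section of a vector bundle, the Gysin map followed by pushforward is multiplication by the Euler class. For a closed embedding of smooth varieties, the Gysin map is dual to the induced map of ordinary motives.

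## 4. Curves and their Milnor numbers

We define the Milnor number of a curve on $X$ and show that it cannot decrease under degeneration.

Let $C\subset(X,0)$ be a reduced curve germ, possibly empty, with strict transform $\widetilde C$. Put $\nu_v=\widetilde C\cdot E_v$. The *class* of $C$ is $[\nu]\in H_1(Y)$.

**Definition 4.1.** The *Milnor number* of $C$ is
$$\mu(C)=1-\nu^tM^{-1}(\nu+\kappa)+\sum_{p\in\widetilde C\cap E}\big(\mu_p(\widetilde C)-1\big),$$
where $\mu_p$ is the usual Milnor number of a plane curve. For a non-reduced curve we put $\mu=\infty$.

Blowing up a point of multiplicity $a$ on $\widetilde C$ raises the middle term by $a(a-1)$ and lowers the sum by the same amount. So $\mu(C)$ does not depend on the resolution. Since $\widetilde C\cap E$ has at most $|\nu|$ points,
$$\mu(C)\ \ge\ \mu_0(\nu):=1-\nu^tM^{-1}(\nu+\omega).\tag{4.1}$$
Equality holds if $\widetilde C\cup E$ has normal crossings.

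Suppose $C$ is nonempty and has class $0$. On a resolution with normal crossings, $x=-M^{-1}\nu$ is a positive integer vector. It defines an open book on $Y$ whose binding is the link of $C$; see [EN]. The page is glued from $x_v$-fold covers of spheres with $\delta_v+\nu_v$ holes. Therefore
$$\chi(\text{page})=\sum_v x_v(2-\delta_v-\nu_v)=1-\mu(C).\tag{4.2}$$

A *family of resolutions* is a holomorphic submersion $\mathcal X\to\Delta$ onto a disc, together with a relative normal crossing divisor $\mathcal E$, whose fibres are resolutions with graph $\Gamma$. After shrinking, $\mathcal E$ can be contracted fibrewise by a proper map to a Stein space [R].

**Proposition 4.2.** *Let $\mathcal C$ be an effective divisor in a family of resolutions, containing no fibre and no component of $\mathcal E$. Let $C_\lambda$ be the curve germ given by the non-exceptional part of its fibre over $\lambda$. If $C_0$ is reduced, then $\mu(C_\lambda)\le\mu(C_0)$ for small $\lambda$. If equality holds, then $b(C_\lambda)=b(C_0)$.*

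*Proof.* Choose a closed tubular neighborhood $N$ of $E$ in which $\widetilde C_0$ is a union of cones, and identify nearby fibres smoothly. For small $\lambda\ne0$, the curve $D=\mathcal C_\lambda\cap N$ contains no $E_v$, so it has no compact component. It is smooth and transverse along $\partial N$, hence reduced.

For a reduced curve $G$ put $g(G)=-\chi(G)+\sum_p\mu_p(G)$. This is minus the Euler characteristic of a smoothing of $G$. By the adjunction formula, $g(D)=D\cdot D+K\cdot D$, with both terms computed relative to a framing of $\partial D$.

The relative homology classes of $D$ and $\widetilde C_0$ differ by a cycle $z$. Writing $\nu'=\nu(C_0)$ and $\nu=\nu(C_\lambda)$, we get $\nu=\nu'+Mz$ and
$$g(D)-g(\widetilde C_0)=2\nu'\cdot z+\langle z,z\rangle+\kappa\cdot z=\nu^tM^{-1}(\nu+\kappa)-\nu'^tM^{-1}(\nu'+\kappa).$$
We also have
$$g(\widetilde C_0)=\sum_p(\mu_p(\widetilde C_0)-1),\qquad g(D)=g(D\setminus E)+\sum_{p\in D\cap E}(\mu_p(D)-1).$$
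Hence
$$\mu(C_0)-\mu(C_\lambda)=g(D\setminus E).\tag{4.3}$$

Let $G$ be a connected component of $D\setminus E$. Its smoothing is a connected surface with at least one boundary circle, and with one puncture for each branch of $C_\lambda$ that it contains. If it has a puncture, then $g(G)\ge0$, with equality only for a once-punctured disc.

Suppose it has no puncture. Then $\partial G$ is a small perturbation of the link of a union $C'$ of branches of $C_0$. Apply the computation above to $G$ and $C'$ in place of $D$ and $C_0$. It shows that $C'$ has class $0$ and that $\mu(C')-1=g(G)$. If $g(G)\le0$, then by (4.2) $Y$ has an open book whose page is a disc or an annulus. This would make $Y$ a lens space or $S^3$. So $g(G)>0$.

Thus (4.3) is nonnegative. If it vanishes, every $G$ joins exactly one branch of $C_\lambda$ to exactly one boundary circle, and $b(C_\lambda)=b(C_0)$. ∎

**Remark 4.3.** The assumption on $Y$ is needed here. In $\mathbb C^2$, a smooth curve has $\mu=0$ and can move off the origin, while the empty curve has $\mu=1$.

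## 5. The invariant

This section constructs the varieties $\Sigma^{\mu,b}$ and proves that their homology is a topological invariant.

### 5.1. Spaces of curves

Choose a line bundle $L_0$ on $\widetilde X$ of degree $c_v$ on each $E_v$. Choose also a finite-dimensional vector space $B$ with a linear surjection onto $H^1(\widetilde X,\mathcal O)$. The bundles $L_\beta=L_0\otimes\exp\beta$, for $\beta\in B$, exhaust the line bundles with these degrees.

Since $H^1(E,\mathcal O)=0$, we may use cocycles vanishing along $E$. So the $L_\beta$ form an algebraic family on every effective cycle, and this family is constant on $E$.

For $x\le y$ put $L_\beta[x,y]=L_\beta(-x)/L_\beta(-y)$. This is a line bundle on the cycle $y-x$, with Euler characteristic $\chi_k(y)-\chi_k(x)$ by Riemann–Roch. Define
$$\mathcal D(x,y)=\{(\beta,[\sigma])\ :\ \beta\in B,\ \ 0\ne\sigma\in H^0(L_\beta[x,y])\},$$
where $\sigma$ is taken up to scalars. This is a projective scheme over $B$ with a tautological line bundle $\mathcal O(1)$. Equations for it are given in Section 7.1.

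Call $y$ *deep* if $H^1(\widetilde X,L_\beta(-y))=0$ for all $\beta$. By Grauert–Riemenschneider vanishing this holds when $c-My\ge\kappa$, so there are arbitrarily large deep cycles. Fix a cycle $x^-\le M^{-1}c$ and a large deep cycle $x^+$, and put
$$\mathcal D=\mathcal D(x^-,x^+).$$

Each point of $\mathcal D$ lifts to a section of $L_\beta(-x^-)$ on $\widetilde X$. As a meromorphic section of $L_\beta$, the lift has divisor $\widetilde C+x$, where $C$ is a curve with $\nu=c-Mx$. Conversely, every curve of class $h$ is the divisor of such a section, because $\nu\ge0$ forces $x\ge M^{-1}c$. So $\mathcal D$ is a space of jets of curves of class $h$.

Put $d=\dim B+\chi_k(x^+)-1$. For locally closed $\Sigma\subset\mathcal D$ define
$$\operatorname{codim}\Sigma=d-\dim\Sigma,\qquad H_{i,n}(\Sigma)=H^{\rm w}_{i,\,2(d-n)}(\Sigma),\qquad n\in\tfrac12\mathbb Z.$$
Then $H_{i,n}(\Sigma)=0$ for $n<\operatorname{codim}\Sigma$. The operator $U=c_1(\mathcal O(1))$ raises $n$ by one.

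The *order* of a point is the largest $x\le x^+$ with $\sigma\in H^0(L_\beta[x,x^+])$. Let $\mathcal D_x$ be the scheme of points of order $x$. Put $Z=x^+-x$, and let $E_I$ be its reduced support. We need two more spaces:

- $\mathcal D_x^E\subset\mathbb PH^0(E_I,L_0(-x))$ is the open set of sections that are nonzero on every component;
- $\operatorname{ECa}(Z)$ is the scheme of effective Cartier divisors on $Z$ with degree $\nu_v=(c-Mx)_v$ on each $E_v$, $v\in I$.

The next lemma builds on [NN].

**Lemma 5.1.** *The map $\mathcal D_x\to\mathcal D^E_x$ is a composition of affine bundles. If nonempty, $\mathcal D_x$ is smooth of codimension $\chi_k(x)$. If $E_I=E$, then $\mathcal D_x\to\operatorname{ECa}(Z)$ is an affine bundle.*

*Proof.* A line bundle on $E_I$ with a section nonzero on every component has no $H^1$. So $\operatorname{ECa}(E_I)$ is the quotient of $\mathcal D_x^E$ by the free action of a torus of dimension $\chi(\mathcal O_{E_I})-1$. It is smooth of dimension $\sum_I\nu_v$.

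Thicken $E_I$ to $Z$ by adding one component $E_v$ at a time. Each step is an extension by a square-zero ideal $J$, which is a line bundle on $E_v$. Local equations of a divisor $D$ always lift, and the lifts of $D$ form a torsor under $H^0(J\otimes\mathcal O_D(D))$. This space has dimension $\nu_v$. So $\operatorname{ECa}(Z)\to\operatorname{ECa}(E_I)$ is a composition of affine bundles, and $\dim\operatorname{ECa}(Z)=\nu\cdot Z$.

Let $\mathfrak n$ be the nilradical of $\mathcal O_Z$. The map $B\to H^1(\mathcal O_Z)=H^1(\mathfrak n)$ is onto. Hence
$$\mathcal D_x\longrightarrow\operatorname{ECa}(Z)\times_{\operatorname{ECa}(E_I)}\mathcal D^E_x$$
is a torsor under the group of pairs $(\beta,\phi)$, where $\phi$ is a trivialization of $\exp\beta$ on $Z$ extending the given one on $E_I$. Taking logarithms identifies this group with a vector space of dimension $\dim B+\chi(\mathfrak n)$. Adding the dimensions gives
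$$\dim\mathcal D_x=\dim B-1+\nu\cdot Z+\chi(\mathcal O_Z)=d-\chi_k(x).\qquad∎$$

### 5.2. The Milnor strata

Fix a bound $j$. By (4.1), the condition $\mu(C)\le j$ leaves finitely many possibilities for $\nu$, and so for $x$. It also bounds every $\mu_p(\widetilde C)$.

A plane curve germ is determined up to isomorphism by its jet of order $\mu_p+1$. So when $x^+$ is large, the following holds: if one lift of a point of $\mathcal D$ has $\mu\le j$, then all lifts have the same $\mu$ and $b$. These numbers depend only on the image of the point in $\operatorname{ECa}(Z)$. Let $\mathcal D^{\le j}$ be the set of such points. For $\mu\le j$, let $\Sigma^\mu$ and $\Sigma^{\mu,b}$ be the level sets.

These sets have a local description. Choose a coordinate $z$ on each $E_v$ with one node at $\infty$, and let $E_v^\circ\subset\mathbb C$ be the complement of the nodes. This is a smooth affine curve with trivial Picard group, so its formal neighborhood is $E_v^\circ\times\operatorname{Spf}\mathbb C[[u]]$.

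Fix the local intersection numbers of a divisor with the two components of $E$ at each node. This cuts $\operatorname{ECa}(Z)$ into locally closed pieces, each of which is a product
$$\prod_vP_v\times\prod_{\text{nodes }e}P_e.\tag{5.1}$$
Here $P_e$ is a variety of Cartier divisors on the complete local ring of $Z$ at $e$. The variety $P_v$ consists of the monic polynomials $f\in(\mathbb C[u]/u^{Z_v})[z]$ of a given degree such that $f(0,z)$ does not vanish at the nodes.

The sum in Definition 4.1 is a sum of upper semicontinuous functions on these factors. On $P_e$ the function is $\mu_e-1$, or $0$ if the divisor misses $e$. On $P_v$ it is $\operatorname{ord}_u\operatorname{disc}(f)-\deg f$, by the formula $(f\cdot f_z)_p=\mu_p+(f\cdot u)_p-1$. In particular the sets above are constructible.

**Lemma 5.2.** *The set $\mathcal D^{\le j}$ is open, and $b$ is locally constant on each $\Sigma^\mu$.*

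*Proof.* By constructibility, it suffices to test both claims on holomorphic arcs in $\mathcal D$. An arc gives a line bundle $\mathcal L$ on $\widetilde X\times\Delta$ and a section of $\mathcal L[x^-,x^+]$.

Let $\pi$ be the contraction of $E\times\Delta$. Since $x^+$ is deep, Nakayama's lemma gives $R^1\pi_*\mathcal L(-x^+)=0$ near $\lambda=0$. So the section lifts to $\mathcal L(-x^-)$. Remove the components of $E\times\Delta$ from its divisor and apply Proposition 4.2. ∎

**Definition 5.3.** Set $\mathcal H^{\mu,b}_{i,n}(Y,h)=H_{i,n}(\Sigma^{\mu,b})$.

By Lemma 5.2, $H_{i,n}(\Sigma^\mu)=\bigoplus_b\mathcal H^{\mu,b}_{i,n}$. By (W2), the total rank is finite for each $\mu$.

### 5.3. Invariance

Consider the modules $H_{*,*}(\{\mu_1\le\mu\le\mu_2\})$ for $\mu_2\le j$, together with their long exact sequences and the splitting of $H_{*,*}(\Sigma^\mu)$ by $b$. We call this collection the *system up to $j$*.

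**Theorem 5.4.** *For each $j$, the system up to $j$ is an invariant of $(Y,h)$.*

*Proof. Step 1: auxiliary choices.* Enlarging $B$ multiplies $\mathcal D$ by an affine space, and changing $L_0$ translates $B$. Decreasing $x^-$ does not change the reduced variety $\mathcal D$, since it admits no new sections. Replacing $c$ by $c-Mx$ twists all the bundles by $-x$.

Now let $y\ge x^+$ be deep. The subvariety $\mathcal D(x^+,y)\subset\mathcal D(x^-,y)$ has codimension $\chi_k(x^+)$. Its complement is an affine bundle over $\mathcal D$ of rank $\chi_k(y)-\chi_k(x^+)$. The normalization by $d$ absorbs all these changes.

*Step 2: Neumann moves.* Blow up a point of $E$, and pull back $L_\beta$ and $x^\pm$. By the projection formula, $\mathcal D$ is unchanged and $x^+$ remains deep. The numbers $d$ and $k^2+s$ and the functions $\mu$ and $b$ are also unchanged. It remains to compare two resolutions with the same graph.

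*Step 3: a family joining two analytic structures.* We use a description in the style of Laufer [L]. The formal neighborhood of $E$ is glued from the charts $E_v^\circ\times\operatorname{Spf}\mathbb C[[u]]$ and formal bidiscs at the nodes.

At a node on $E_v$, let $\zeta$ be the local parameter $z-z_e$ or $1/z$. Choose coordinates $\xi,\eta$ on the bidisc which cut out the two components of $E$ and restrict to these parameters. If $E_v=\{\xi=0\}$, the gluing has the form
$$\eta=\zeta+u\alpha,\qquad \xi=u\zeta^l(\gamma+u\alpha'),\qquad \alpha,\alpha'\in\mathbb C((\zeta))[[u]],\quad\gamma\in\mathbb C[[\zeta]]^\times.$$
After rescaling $u$, we have $l=0$ at the finite nodes. The value of $l$ at $\infty$ is then determined by $m_v$.

Choose $x^+$ with $c-Mx^+\ge\kappa$. The variety $\mathcal D$ and its strata depend, up to the choice of $B$, only on the scheme $x^+-x^-$. This scheme depends on finitely many coefficients of the gluing. Indeed, high powers of $u$ vanish on it, and high powers of $\zeta$ are absorbed by coordinate changes at the node. So we may assume that $\alpha,\alpha',\gamma$ are Laurent polynomials.

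Interpolate $z_e,\alpha,\alpha',\gamma$ linearly between the two resolutions. Let $T\subset\mathbb A^1$ be the open set on which the nodes are distinct and every $\gamma(0)\ne0$. We obtain an algebraic family of formal neighborhoods over $T$. Locally on $T$, the same formulas glue a holomorphic family of resolutions.

Define $L_0$ by monomial transition functions. Let $B$ be spanned by finitely many cocycles $u^a\zeta^l$ with $a\ge1$, chosen to span $H^1(\mathcal O)$ on every fibre. The constructions of Sections 5.1 and 5.2 then apply over $T$. In particular Lemma 5.2 holds on the total space, since Proposition 4.2 was proved for families.

*Step 4: constancy.* Let $\mathcal T\subset\mathbf{DM}(T)$ be the thick subcategory generated by constant Chow motives. Call a $T$-variety $f\colon W\to T$ *tame* if $f_!\mathbb Z\in\mathcal T$. Constant families are tame, and tameness is preserved by fibre products and affine bundles. If two of a variety, a closed subvariety and its complement are tame, so is the third.

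We claim that $\Sigma^\mu$ is tame. Use Lemma 5.1 and (5.1), where the factors $P_e$ are constant. It then suffices to treat the level sets of $\operatorname{ord}_u\operatorname{disc}$ on $P_v$.

Start with the constant family of all monic polynomials of a given degree and a given order of discriminant. Stratify it by the multiplicities of $f(0,z)$ at the nodes. By Hensel's lemma, each stratum other than the open one is stratified by products of constant varieties with level sets in a $P_v$ of smaller degree. By induction on the degree, the open stratum is tame. This proves the claim.

Consequently every variety in the system is tame. For $\lambda\in T$, consider the functor $N\mapsto H^{\rm w}_{0,a}((\lambda^*N)^\vee)$ on $\mathcal T$. By base change and duality, it computes the weight homology of the fibre over $\lambda$.

Since $T$ is smooth, constant Chow motives satisfy the hypothesis of (W1). Morphisms between them are given by algebraic cycles on $T\times P\times P'$. The fibres of such a cycle over different points of $T$ are homologous. So the functors for different $\lambda$ agree on constant Chow motives, and by (W1) they are isomorphic on $\mathcal T$. The isomorphism respects the long exact sequences, the splitting by $b$, and $U$, since all of these come from morphisms in $\mathcal T$. ∎

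## 6. Recovering the $q$-series

This section computes the Euler characteristic of $\mathcal H$ and its radial limits.

*Proof of Theorem 1.1.* Invariance follows from Theorem 5.4. By (W2),
$$\sum_{i,n}(-1)^{i+2n}\operatorname{rk}\mathcal H^{\mu,b}_{i,n}=\chi(\Sigma^{\mu,b}).$$
By Lemma 5.1, we may compute this Euler characteristic on the pieces (5.1).

A torus acts on each piece, by scaling $u$ on each $P_v$ and both local coordinates on each $P_e$. The action preserves $\mu$ and $b$, so only its fixed points contribute.

A fixed point of $P_e$ is a principal monomial ideal generated by a non-zero-divisor, so it is the unit ideal. A fixed point of $P_v$ is a polynomial $f(z)$ independent of $u$. It has finite Milnor number only if it is square-free.

Thus the contributing curves form the spaces $\prod_v\operatorname{Conf}_{\nu_v}(E_v^\circ)$ of unordered configurations, one for each $\nu\ge0$ of class $h$. These curves are transverse to $E$, so they have $\mu=\mu_0(\nu)$ and $b=|\nu|$. Since $\chi(\operatorname{Conf}_a(E_v^\circ))=\binom{2-\delta_v}{a}$, we get
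$$\sum_{\mu,b}(-1)^b\chi(\Sigma^{\mu,b})\,q^\mu t^{b-1}=\sum_{\nu\ge0,\ [\nu]=h}(-1)^{|\nu|}\prod_v\binom{2-\delta_v}{\nu_v}q^{\mu_0(\nu)}t^{|\nu|-1}.$$
Finally, $\omega^2=\kappa^2-\sum m_v-2s-2$. This gives
$$-\frac{3s+\sum m_v+(2\nu+\omega)^2}{4}=\mu_0(\nu)-\frac{\kappa^2+s+2}{4},$$
and the theorem follows from (2.1). ∎

The next proof is the analogue for $\widehat Z^+$ of Murakami's theorem [Mu].

*Proof of Theorem 1.3.* For $\alpha\in(\mathbb Z/2r)^s$ and $\phi\in\mathbb C^s$, put
$$G_\alpha(\phi)=\mathbf e\Big(\frac{\langle\alpha,\alpha\rangle}{4r}\Big)\prod_v(w_v^{-1}-w_v)^{2-\delta_v},\qquad w_v=\mathbf e\Big(\frac{\alpha_v}{2r}\Big)e^{i\phi_v}.$$
Let $S(\alpha)=\{v:\alpha_v\in\{0,r\}\}$. By [GPPV, (A.12)],
$$\mathrm{WRT}_r(Y)=A\sum_{S(\alpha)=\emptyset}G_\alpha(0),\qquad A=\frac{\mathbf e\big(\frac s8-\frac{3s+\sum m_v}{4r}\big)}{4i\sin(\pi/r)\,(2r)^{s/2}}.$$
Reciprocity of Gauss sums [DT] gives, for $\ell\in\mathbb Z^s$,
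$$\frac1{\sqrt{|\det M|}}\sum_{[g]}\mathbf e\Big(-rg^2-g^tM^{-1}\ell-\frac{\ell^2}{4r}\Big)=\frac{\mathbf e(s/8)}{(2r)^{s/2}}\sum_\alpha\mathbf e\Big(\frac{\langle\alpha,\alpha\rangle}{4r}+\frac{\alpha\cdot\ell}{2r}\Big).$$

Let $\gamma(\theta)$ be the Gaussian probability density proportional to $e^{\langle\theta,\theta\rangle}$. Then
$$e^{\tau\ell^2/4}=\int e^{i\sqrt\tau\,\ell\cdot\theta}\,\gamma(\theta)\,d\theta,$$
where we integrate over $\mathbb R^s+i\mathbf 1$. On this contour $|w_v|<1$ for $\phi=\sqrt\tau\theta$, so the binomial series in (2.1), with $\ell=2\nu+\omega$, can be summed. The expression under the limit in Theorem 1.3 becomes
$$A\,e^{\tau(3s+\sum m_v)/4}\int\sum_\alpha G_\alpha(\sqrt\tau\,\theta)\,\gamma(\theta)\,d\theta.$$
On the contour, each $G_\alpha$ is bounded by a power of $\tau^{-1}$. So the region $|\theta|>\tau^{-1/4}$ is negligible. The terms with $S(\alpha)=\emptyset$ tend to $\mathrm{WRT}_r(Y)$.

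Now fix a nonempty set $S$ and the values of $\alpha$ on it. The sum of the $G_\alpha$ with $S(\alpha)=S$ factors over the vertices of $S$ and the components $\Gamma'$ of $\Gamma\setminus S$.

- The factor of $v\in S$ is $O(\tau^{(2-\delta_v)/2})$, up to a polynomial in $|\theta|$.
- The factor of $\Gamma'$ is holomorphic at $\phi=0$. Let $\delta_{\Gamma'}\ge1$ be the number of edges joining $\Gamma'$ to $S$. Negating $\alpha$ on $\Gamma'$ multiplies the value of this factor at $0$ by $(-1)^{\delta_{\Gamma'}}$. So the factor is $O(\sqrt\tau|\theta|)$ when $\delta_{\Gamma'}=1$.

Contracting each $\Gamma'$ to a vertex gives a tree. Hence
$$\sum_{v\in S}(2-\delta_v)+\#\{\Gamma':\delta_{\Gamma'}=1\}\ \ge\ \sum_{v\in S}(2-\delta_v)+\sum_{\Gamma'}(2-\delta_{\Gamma'})=2.$$
So these terms contribute $O(\tau)$. ∎

## 7. The spectral sequence

The spectral sequence comes from the filtration of $\mathcal D$ by the open sets $\mathcal D^{\le j}$. We first identify its limit and then prove convergence.

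### 7.1. The limit term

By a *cube* we mean an interval $\square=[x,y]$ with $y=x+E_I$ for some set of vertices $I$.

**Lemma 7.1.** *For every cube, $\chi_k(y)-h^0(L_0[x,y])$ is the minimum of $\chi_k$ on the vertices of $\square$. Moreover, $S_n\cap\square$ is empty or contractible.*

*Proof.* We use induction on $|I|$, the case $I=\emptyset$ being clear. Choose $w\in I$ with at most one neighbor in $I$, and let $a$ be the degree of $L_0(-x)$ on $E_w$. Along each edge of $\square$ in direction $w$, the function $\chi_k$ increases by $a$ or $a+1$.

Suppose $a\ge0$. Then the minimum is attained on the face $[x,y-E_w]$, and $S_n\cap\square$ deformation retracts into this face. The kernel of $L_0[x,y]\to L_0[x,y-E_w]$ has degree at least $-1$ on $E_w$, so these two sheaves have the same $h^1$. The quantity in the lemma equals $\chi_k(x)-h^1$, so it is the same for the cube and for the face.

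Suppose $a<0$. Use the face $[x+E_w,y]$ instead. The sheaf $L_0[x,x+E_w]$ has no sections, so $h^0$ is the same for the cube and for the face. ∎

**Proposition 7.2.** *Suppose that $n<\chi_k(x^+)$ and that the box $[x^-,x^+]$ contains $S_n$. Then $H_{i,n}(\mathcal D)\cong H_i(S_n;R)$ for integral $n$, compatibly with $U$. For half-integral $n$ the group vanishes.*

*Proof.* Let $A\subset\widetilde X$ be a union of disjoint discs transverse to $E$. Take so many that $L_\beta(A-x)$ has nonnegative degrees for all $x$ in the box. Then
$$V_x=H^0\big(L_\beta(A)[x,x^+]\big),\qquad Q_x=H^0\big(L_\beta(A)[x,x^+]\big|_A\big)$$
are decreasing families of vector bundles over $B$. Restriction to $A$ gives maps $\rho\colon V_x\to Q_x$, and
$$H^0(L_\beta[x,y])=\ker(V_x/V_y\to Q_x/Q_y).$$
Put $r_y=\operatorname{rk}Q_y$. Then $\operatorname{rk}V_y-r_y=\chi_k(x^+)-\chi_k(y)$.

Let $\mathbb P=\mathbb P(V_{x^-})$, and let $\mathcal Q_y$ be the total space of $Q_y\otimes\mathcal O(1)$ over $\mathbb P$. We view $\rho$ as a section $\mathbb P\to\mathcal Q_{x^-}$ and put
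$$Z_{x,y}=\mathbb PV_x\cap\rho^{-1}(\mathcal Q_y).$$
In particular $Z_{x^-,x^+}=\mathcal D$.

Let $\iota_x$ be the inclusion of $\mathbb PV_x$, let $p$ map $\mathbb P$ to a point, and put $e=\dim\mathbb P$. Define
$$\mathcal N(x,y)=p_*\,\iota_{x*}\iota_x^!\,\rho^!\big(\mathbb Z_{\mathcal Q_y}\big)(e)[2e]\ \cong\ M^c(Z_{x,y})(-r_y)[-2r_y].$$
The isomorphism follows from base change and the smoothness of $\mathcal Q_y$. The first expression shows that $\mathcal N$ is a functor on the poset of intervals, ordered by inclusion. Decreasing $x$ gives a pushforward, and increasing $y$ gives a refined Gysin map. Let $\mathcal P$ be the poset of cubes in the box.

*Step 1: the map $\operatorname{hocolim}_{\mathcal P}\mathcal N\to\mathcal N(x^-,x^+)=M^c(\mathcal D)$ is an equivalence.*

Let $\mathbb P_x\subset\mathbb P$ be the set of vectors of order exactly $x$. By localization, it suffices to prove the claim after $!$-restriction to each $\mathbb P_x$. There the value of the functor on a cube $[x',y']$ is $0$ unless $x'\le x$. Otherwise it is an object $\mathcal G(y')$ depending only on $y'$.

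The cubes with $x'\le x$ form an upward closed subposet, which is a product of zigzags
$$\cdots\to[a-1,a]\leftarrow[a,a]\to[a,a+1]\leftarrow\cdots.$$
Every leftward arrow is sent to an identity. So the homotopy colimit is the value at the right end of the zigzags. This value is $\mathcal G(y)$, where $y=x+E_I$ and $I=\{v:x_v<x_v^+\}$.

It remains to consider $\mathcal G(y)\to\mathcal G(x^+)$. This is the Gysin map for
$$\mathcal D_x\subset Z':=\mathbb P_x\cap Z_{x,y}.$$
The variety $Z'$ is an affine bundle over $\mathcal D_x^E$ with fibre $B\times V_y$. By Lemma 5.1, the scheme $\mathcal D_x$ is smooth, and its codimension in $Z'$ is $\operatorname{rk}V_y-\chi_k(x^+)+\chi_k(y)=r_y$. So it is cut out transversally.

Both $\mathcal D_x$ and $Z'$ are iterated affine bundles over $\mathcal D^E_x$. Hence the inclusion induces an isomorphism of ordinary motives. By (W3), the Gysin map is an isomorphism.

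*Step 2: the homotopy colimit.*

For a cube $\square=[x,y]$, the family $L_\beta[x,y]$ is constant. So $Z_{x,y}$ is a projective bundle over the affine space $B$, with fibres of dimension $\operatorname{rk}V_y+h^0(L_0[x,y])-1$.

Apply $H^{\rm w}_{i,2(d-n)}$ to $\mathcal N(\square)$, where $n<\chi_k(x^+)$. The result is $R$ if $i=0$, $n\in\mathbb Z$ and $n\ge\chi_k(y)-h^0(L_0[x,y])$, and is zero otherwise. By Lemma 7.1, for integral $n$ it equals $H_i(S_n\cap\square;R)$.

The generators are classes of linear subspaces, and pushforward to $\mathbb P$ is injective on them. The Euler class of $(Q_y/Q_{y'})\otimes\mathcal O(1)$ is a power of $U$, because $B$ is an affine space. So by (W3), the maps of the diagram take generators to generators. The same holds for $U$.

The spectral sequence of the homotopy colimit is therefore concentrated in one row. That row is the homology of $\mathcal P$ with coefficients in $\square\mapsto H_0(S_n\cap\square;R)$. The nonempty sets $S_n\cap\square$ are contractible, and $S_n$ is their homotopy colimit. So this homology is $H_*(S_n;R)$. ∎

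### 7.2. Convergence

**Lemma 7.3.** *Given $n$, the complement of $\mathcal D^{\le j}$ has codimension greater than $n$ once $j$, and then $x^+$, are large enough.*

*Proof.* By Lemma 5.1, only the finitely many orders $x$ with $\chi_k(x)\le n$ matter. Fix one of them. As $x^+$ grows, the smooth varieties $\mathcal D_x$ form a tower of affine bundles. The sets $\{\mu>j\}$ form a decreasing sequence of closed subsets, each pulled back from a finite stage.

Suppose their codimensions were bounded. Then the codimension would eventually be constant, and some irreducible component of that codimension would belong to all later sets. This would give a jet, at a finite stage $x^+$, all of whose lifts are non-reduced.

Let $\sigma$ be a lift of this jet. Choose a section $\sigma'$ of $L_\beta(-x^+)$ which does not vanish identically on any non-exceptional component of the divisor of $\sigma$. By Bertini's theorem, a general member of the pencil $\sigma+a\sigma'$ defines a reduced curve. This is a contradiction. ∎

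*Proof of Theorem 1.2.* The long exact sequences of the open sets $\mathcal D^{\le j}$ form an exact couple on which $U$ acts. Its first page is
$$\bigoplus_\mu H_{*,*}(\Sigma^\mu)=\mathcal H(Y,h).$$
The connecting maps go from an open set to its closed complement. So $d^r$ lowers $i$ by one, preserves $n$, and raises $\mu$ by $r$. By Theorem 5.4, the groups on each page are invariants of $(Y,h)$.

Fix $n$. By Lemma 7.3, only finitely many $\mu$ contribute, and $H_{*,n}(\mathcal D^{\le j})=H_{*,n}(\mathcal D)$ for large $j$. By Proposition 7.2, this group is $H_*(S_n;R)$, compatibly with $U$. For large $n$, the map $U$ is an isomorphism on both sides, so a single large box identifies the two $R[U]$-modules. The statement about $HF^-$ follows from Zemke's theorem. ∎

In particular $\mathcal H(Y,h)$ is nonzero for every $h$, whether or not $\widehat Z^+_h$ vanishes.

**Example 7.4.** Let $Y=\Sigma(2,3,7)$. Its graph has a central vertex of weight $-1$ and three leaves $E_2,E_3,E_7$ of weights $-2,-3,-7$. Here $\kappa^2+s=0$, and we take $c=0$. The inequality (4.1) shows that the following table lists all strata with $\mu\le6$. Each is given up to affine bundles.

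| curve | $\mu$ | $b$ | stratum | generators $(i,n)$ |
|---|---|---|---|---|
| empty | 1 | 0 | point | $(0,0)$ |
| one branch transverse to $E_7$ | 2 | 1 | point | $(0,0)$ |
| two branches transverse to $E_7$ | 5 | 2 | $\mathbb C^*$ | $(0,1),\ (1,2)$ |
| one smooth branch simply tangent to $E_7$ | 6 | 1 | $\mathbb C^*$ | $(0,2),\ (1,3)$ |
| one branch transverse to $E_3$ | 6 | 1 | point | $(0,2)$ |

The Euler characteristic is $q^{1/2}(t^{-1}-q-q^5+\cdots)$. At $t=1$ this is the beginning of the series $\widehat Z$ for this manifold. The third and fourth rows are invisible in it.

The discriminant of a quadratic polynomial vanishes to first order along the polynomials with a double root. So $d^1$ maps the generator $(1,2)$ of the third row to the generator $(0,2)$ of the fourth, up to sign. Two generators survive at $n=0$, and one each at $n=1$ and $n=2$. These are the bottom levels of the graded root of $\Sigma(2,3,7)$, whose two leaves correspond to the empty curve and to the curve transverse to $E_7$.
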